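# The prime factors of ratios of critical Rankin–Selberg $L$-values

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Critical values and Selmer groups
3. Selmer groups under tame twists
4. Ordinary cohomology and the intertwining operator
5. The boundary of $U(N,N)$
6. The prime factorization

## 1. Introduction

Eisenstein cohomology shows that the quotient of two consecutive critical values of a Rankin–Selberg $L$-function is algebraic, possibly after division by a period (see [HR], [Ra]). At the end of [Ha1] Harder normalizes this period up to units, so that the quotient has a prime factorization. He expects the prime factors to be visible in the integral cohomology of arithmetic groups. In this note we give an arithmetic interpretation of these primes and of their exponents. We work over an imaginary quadratic field $F$, where no period is needed.

Let $\pi_1,\pi_2$ be cuspidal representations of $GL_{n_1}/F$ and $GL_{n_2}/F$ which are cohomological up to twist. Suppose that $0$ and $1$ are critical for the completed $L$-function $L(s)=L(s,\pi_1\times\pi_2^\vee)$ and that both values are non zero. Let $\nu$ be the exponent in $L(0)/L(1)$ of a prime above $p$. Let $W$ be the Galois representation attached to $\pi_1\times\pi_2^\vee$, and let $\ell(W)$ be the length of its Bloch–Kato Selmer group. For split ordinary primes which satisfy the conditions of section 2.2 we prove
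$$-\ell(W^\vee)\le \nu\le \ell(W)$$
(Theorem 6.1). So every such prime factor of the ratio produces Selmer classes. Then we determine the exponent (Theorem 6.2):
$$\ell(W)=\ell(W^\vee)+\nu\qquad\text{whenever }\nu\ne0 .$$
This is the formula which the Tamagawa number conjecture [BK] predicts for the quotient of the two values. The ranks are arbitrary, and we assume neither self-duality nor interlacing of the weights. We do not prove the formula at primes with $\nu=0$.

The construction of Selmer classes from Eisenstein congruences goes back to Ribet [Ri]. For $n_1=n_2=1$ Berger [Be1], [Be2] carried it out in Eisenstein cohomology, and he identified torsion in the cohomology as the main obstacle. In that case exact formulas come from Rubin's main conjecture [Ru]. For modular forms there are the lower bounds of Skinner–Urban [SU] and Wan [Wa]. For conjugate self-dual representations of $GL_n\times GL_{n+1}$ there are upper bounds (see [LTXZZ], [LTX]). Congruences between ratios for modular forms are studied in [NR]. We know of no earlier formula for the exponents of these ratios in arbitrary rank.

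The proof turns the torsion to account. Put $N=n_1+n_2$. A denominator of the ratio prevents a boundary class of $GL_N$ from extending to the interior. We move this obstruction into the middle degree of the boundary of $U(N,N)$, using the degree shifting of [ACC] for one particular shuffle of the ordinary parameters. By the vanishing theorem of Caraiani–Scholze and Koshikawa the obstruction then forces a congruence with cusp forms in characteristic zero. The lattice construction of [BC1] gives extensions in three Selmer groups. We remove two of them by twisting $\pi_1$ and $\pi_2$ by a common character, which does not affect the ratio.

To pass from the inequality to the equality we twist $\pi_1$ alone, in such a way that the characteristic elements of the Selmer groups become irreducible. The auxiliary primes are chosen in the manner of [MR], and the limit over these primes follows Taylor and Wiles.

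## 2. Critical values and Selmer groups

### 2.1 The general setup

Let $F\subset\mathbb C$ be imaginary quadratic and let $c$ be complex conjugation. We fix $\bar{\mathbb Q}_p\cong\mathbb C$ and a finite extension $E/\mathbb Q_p$, which we enlarge when necessary. Its ring of integers, uniformizer, residue field and valuation are $\mathcal O,\varpi,k,\operatorname{val}$. Frobenius elements are geometric. We identify algebraic Hecke characters with Galois characters, so that $|\cdot|$ is the cyclotomic character $\epsilon$.

The representations $\pi_1,\pi_2$ need not be unitary. We assume that there is a partition $\{1,\dots,N\}=I_1\sqcup I_2$ such that $\pi_{\alpha,\infty}$ is induced from the characters $z^{a_i}\bar z^{b_i}$ with $i\in I_\alpha$, where
$$a_i,b_i\in\tfrac{N-1}2+\mathbb Z,\qquad a_1>\dots>a_N,\qquad b_1<\dots<b_N. \tag{2.1}$$
By purity $a_i+b_i=2s_\alpha$ is constant on $I_\alpha$. Condition (2.1) makes $0$ and $1$ critical, and every pair of consecutive critical values of cohomological representations has this form after a twist. The function $L(s)$, which includes the $\Gamma$-factors, is entire. Only a central critical value can vanish, so $L(0)$ and $L(1)$ are not both zero. If neither is zero we put $\nu=\operatorname{val}(L(0)/L(1))$.

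Let $\rho_\alpha:G_F\to GL_{n_\alpha}(\mathcal O)$ correspond to $\pi_\alpha|\det|^{(1-N)/2}$ (see [HLTT], [Sch]). Away from $p$ it is compatible with the local Langlands correspondence up to semisimplification [Va]. We put
$$\rho=\rho_1\oplus\rho_2,\qquad W=\operatorname{Hom}(\rho_2,\rho_1),\qquad \rho^\dagger=\rho^{c\vee}\epsilon^{1-2N}.$$
A bar denotes reduction modulo $\varpi$, and $\ell(W)\le\infty$ is the length of $H^1_f(F,W\otimes E/\mathcal O)$.

Let $\Sigma$ be a finite set of finite places which contains the places above $p$ and those where $F,\pi_1$ or $\pi_2$ ramifies. The set $\Sigma$ and all larger sets $S$ below are stable under $c$. We call a place $v$ *neutral* for a representation over $k$ if its restriction to $G_v$ has no constituent $1$, $\bar\epsilon$ or $\bar\epsilon^{-1}$. We call a representation *generic* if there is a split prime $l\ne p$, above which it is unramified and no quotient of two of its Frobenius eigenvalues is $l$. There are then infinitely many such $l$.

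### 2.2 The assumptions on $p$

**a)** The prime $p>\max(2N,10)$ splits in $F$ and does not divide the class number. The cohomological twists of $\pi_1,\pi_2$ are unramified and ordinary above $p$.

**b)** The $\bar\rho_\alpha$ are absolutely irreducible and $\bar\rho$ is generic. Some $z\in\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q^{ab})$ has no fixed vector in $\bar W\oplus\bar W^c$.

Write $p=\mathfrak p\bar{\mathfrak p}$, where $\mathfrak p$ comes from $F\subset\mathbb C\cong\bar{\mathbb Q}_p$. By [ACC, Cor. 5.5.2] the restriction of $\rho_\alpha$ to $G_v$ is upper triangular for $v\mid p$. On inertia its diagonal characters $\delta_{v,i}$, $i\in I_\alpha$, are $\epsilon^{a_i+(1-N)/2}$ at $\mathfrak p$ and $\epsilon^{b_i+(1-N)/2}$ at $\bar{\mathfrak p}$. The larger exponents come first. We interleave the two flags to a flag on $\rho$, in the order $1,\dots,N$ at $\mathfrak p$ and $N,\dots,1$ at $\bar{\mathfrak p}$. This also gives flags on $\rho^\dagger$.

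In $\operatorname{Hom}(\rho,\rho)$ and $\operatorname{Hom}(\rho,\rho^\dagger)$ let $\operatorname{Hom}_v^+$ consist of the maps which send the $i$-th step into the $(i-1)$-th for all $i$. Direct summands such as $W$ inherit submodules $W_v^+$.

**c)** The places in $\Sigma$ are neutral for $\bar W$. For $v\mid p$ the $\bar\delta_{v,i}$ are distinct, and $I_1$ is the only set of $n_1$ indices for which their product is $\det\bar\rho_1|_{G_v}$.

**d)** The module $\operatorname{Ind}_F^{\mathbb Q}\operatorname{Hom}(\bar\rho,\bar\rho^\dagger)$ has a composition series whose factors $U$ are absolutely irreducible and satisfy
$$\dim U^+\le\min(\dim U^{c=1},\dim U^{c=-1}).$$
Here $U^+$ is induced by $\operatorname{Hom}^+_{\mathfrak p}\oplus\operatorname{Hom}^+_{\bar{\mathfrak p}}$.

For the exact formula we also need a condition of the kind used for Euler systems. Let $F_W$ be the field cut out by $W$, $W^c$ and $\epsilon$.

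**e)** The module $\bar W$ is absolutely irreducible and not isomorphic to $\bar W^\vee(\pm1)$. The group $H^1(F_W/F,U)$ vanishes for $U=\bar W,\bar W^\vee,\bar W(1),\bar W^\vee(1)$. Some $\tau\in G_{F(\mu_{p^\infty})}$ has, with multiplicity, exactly one eigenvalue congruent to $1$ on $W$ and at most one on $W^c$, and these eigenvalues are different from $1$.

### 2.3 Some comments

The assumptions are symmetric in $\pi_1,\pi_2$. We add to $\Sigma$ a large split prime with Frobenius $z$. It is neutral, and it allows us to choose all levels neat.

Condition d) is a form of Hodge symmetry. It holds if the four tensor products $\bar\rho_\alpha\otimes\bar\rho_\beta^c$ are absolutely irreducible and the two mixed ones are distinct. Indeed, the Asai factors then have $\dim U^+=\binom{n_\alpha}2$ and eigenspaces of dimensions $\binom{n_\alpha}2$ and $\binom{n_\alpha+1}2$. For the mixed factors all three dimensions are $n_1n_2$. A conjugate self-dual $\pi_\alpha$ with irreducible $\operatorname{ad}^0\bar\rho_\alpha$ is also allowed. Each Asai factor then loses a line, which lies in the larger eigenspace by [BC2].

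For an example take $\pi_1$ from a modular elliptic curve without complex multiplication which is not geometrically isogenous to its conjugate. Take for $\pi_2$ a Hecke character such that $|s_1-s_2|\ge2$ and its exponents differ from those of $\pi_1$ by at least $2$. Serre's open image theorem then gives a)–e) for a set of split primes of relative density one.

## 3. Selmer groups under tame twists

### 3.1 Selmer complexes

Let $F_0$ be $\mathbb Q$ or $F$, let $R$ be a local ring finite over $\mathcal O$, and let $V$ be a finite free $R$-module with an action of $G_{F_0,S}$. Suppose that $G_v$-stable free submodules $V_v^+$ with free quotients are given for $v\mid p$. We assume that these places are neutral for $\bar V$ and that $\bar V$ has no invariants. Then
$$C_S(V)=\operatorname{fibre}\Big(R\Gamma(G_{F_0,S},V)\to\bigoplus_{v\mid p}R\Gamma(G_v,V/V_v^+)\Big)$$
is represented by a matrix $R^r\to R^{r'}$ in degrees $1,2$. It commutes with base change, and it does not change if we add a neutral place to $S$. Let $X_S(V)$ be the cokernel of the transposed matrix. For a finite $R$-module $Y$ we have
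$$\operatorname{Hom}_R(X_S(V),Y)=\ker\Big(H^1(G_{F_0,S},V\otimes Y)\to\bigoplus_{v\mid p}H^1(G_v,V/V_v^+\otimes Y)\Big).$$

For $F_0=\mathbb Q$ the Euler characteristic formula gives $r-r'=\dim\bar V^+-\dim\bar V^{c=1}$. For $F_0=F$ and twists of $W$ or $W^\vee$ it gives $r=r'$, so that $\det C_S(V)$ is defined up to a unit. By c) the local conditions for $W$ and $W^\vee$ are those of Bloch and Kato. If $\phi_v$ is a Frobenius element and $q_v$ is the norm of $v$, we get
$$\operatorname{val}\det C_S(W)=\ell(W)+\sum_{v\in S\setminus\Sigma}\operatorname{val}\det(1-q_v\phi_v\mid W), \tag{3.1}$$
and likewise for $W^\vee$.

### 3.2 Auxiliary primes

Let $U$ be absolutely irreducible over $k$ and not isomorphic to $U^*=U^\vee(1)$. Assume that all places in $S$ are neutral for $U$. Put $H=H^1(C_S(U))$ and $H^*=H^1(C_S(U^*))$, with orthogonal local conditions. Then $H^*$ is dual to $H^2(C_S(U))$.

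Let $\mathcal L/F_0$ be a Galois extension unramified outside $S$ which contains $\mu_{p^\infty}$ and over which $U$ is trivial. We assume $H^1(\mathcal L/F_0,U\oplus U^*)=0$. We consider elements $\tau\in G_{F(\mu_{p^\infty})}$ which act trivially on their generalized $1$-eigenspace in $U$. Let $e_\tau$ be the projector onto that space. We get a bilinear form on $H\times H^*$,
$$B_\tau(x,y)=\langle e_\tau x(\tau),y(\tau)\rangle .$$

**Lemma 3.1.** *Suppose $e_\tau\neq0$, and let $\beta$ be a non zero linear functional on the space of bilinear forms. Then $g\mapsto\beta(B_{g\tau})$ is a non zero polynomial function of degree at most $2$ on a finite elementary abelian quotient of $G_{\mathcal L}$. In particular the $B_{g\tau}$ span the space of bilinear forms.*

*Proof.* Restriction to $G_{\mathcal L}$ is injective on $H$ and $H^*$. Since $U,U^*$ are absolutely irreducible and distinct, the image of $G_{\mathcal L}$ spans $\operatorname{Hom}(H,U)\oplus\operatorname{Hom}(H^*,U^*)$ over $k$. We have $x(g\tau)=x(g)+x(\tau)$, and likewise for $y$. So the quadratic part of our function is the restriction of a non zero quadratic form on this space. By polarization it cannot vanish on a subgroup which spans. ∎

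Now fix a finite family $(\tau_q)_{q\in Q}$ of such elements and one more element $\tau_0$ with $e_{\tau_0}=0$. For each $m$ we choose distinct primes $q\notin S$ of $F_0$, above primes split in $F$ and of norm $\equiv1\bmod p^{2m}$. Their Frobenius elements are to agree with the $\tau_q$ in the finite Galois groups under consideration.

Then we choose primes $q'$, $q\in Q$, of the same kind with Frobenius $\tau_0$. Let $h$ be the class number of $F_0$. We require that, among generators of the $h$-th powers of the primes in $Q$, exactly the one for $q$ is not a $p$-th power modulo $q'$. This is compatible with the other conditions, because the Kummer extensions ramify at the primes in $Q$.

Let $\Delta_m$ be the largest quotient of exponent $p^m$ of the ray class group modulo $\prod qq'$. Inertia generators $\sigma_q$ and Frobenius elements $\phi_q$, $q\in Q$, form a basis of $\Delta_m$ over $\mathbb Z/p^m$. Put $u_q=\phi_q-1$ and $t_q=\sigma_q-1$. The substitution $t_q=u_qs_q$ defines a homomorphism
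$$k[\Delta_m]\to\mathcal R_m=k[u_q,s_q:q\in Q]/(u,s)^{p^m}.$$
Let $S_m$ be $S$ together with the new primes. Galois groups act on these rings through $\Delta_m$.

**Lemma 3.2.** *The complex $C_{S_m}(U\otimes\mathcal R_m)$ is represented by a block triangular matrix. Its diagonal blocks are the scalar matrices $u_q$ of size $\operatorname{rank}e_{\tau_q}$ and a matrix*
$$A\equiv\sum_{q\in Q}c_qs_qB_{\tau_q}\mod (u)+(s)^2,\qquad c_q\in k^\times .$$

*Proof.* The primes $q'$ are neutral. Put $Y=e_{\tau_q}U\otimes\mathcal R_m$. Since the norm of $q$ is $1$ modulo $p^{m+1}$, the local complex at $q$ is the Koszul complex $Y\to Y^2\to Y$ of $(u_q,u_qs_q)$. The map $y\mapsto(y,s_qy)$ defines a subcomplex $[Y\xrightarrow{u_q}Y]$ in degrees $0,1$. The quotient is $[Y\xrightarrow{u_q}Y]$ in degrees $1,2$, and it gives the scalar block.

We take the subcomplexes as local conditions. Modulo the maximal ideal they are the unramified conditions. So the resulting Selmer complex is given by a matrix $A$ which lifts the zero map $H\to\operatorname{Hom}(H^*,k)$. Modulo $(u)$ the Galois module is constant, and the condition on a cocycle is $x(\sigma_q)=s_qe_{\tau_q}x(\phi_q)$. By the reciprocity law the obstruction to lifting $x\in H$ to first order is $\sum c_qs_qB_{\tau_q}(x,\cdot)$. ∎

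### 3.3 Irreducibility of the determinant

**Lemma 3.3.** *Suppose that $\dim H=\dim H^*\geq1$ and that all $e_{\tau_q}$ have rank one. Suppose also that the $B_{\tau_q}$ are all non zero and span the space of bilinear forms. Then for large $m$ the lowest homogeneous part of $\det C_{S_m}(U\otimes k[\Delta_m])$ is an irreducible polynomial of degree $\#Q$ in the $u_q,t_q$.*

*Proof.* The substitution $t_q=u_qs_q$ turns the determinant into $\prod u_q\cdot\det A$, up to a unit. Hence the lowest part is $\prod u_q\cdot f((t_q/u_q)_q)$, where $f$ has degree at most one in each variable. The lowest term of $f$ is a non zero multiple of $f_0=\det\sum c_qs_qB_{\tau_q}$. This is the generic determinant composed with a linear surjection, so it is irreducible. It involves every $s_q$, because $B_{\tau_q}\ne0$.

Our polynomial has degree one in each pair $(u_q,t_q)$. A proper factorization would therefore partition $Q$ into two non empty sets and write $f=f_1f_2$ with separated variables. Taking lowest terms contradicts the two properties of $f_0$. ∎

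## 4. Ordinary cohomology and the intertwining operator

### 4.1 The general context

Let $\mathbf H$ be $GL_a/F$, the quasi-split unitary group $U(a,a)$ for $F/\mathbb Q$, or a Levi subgroup of one of these. Then $\mathbf H(\mathbb Q_p)$ is a product of general linear groups; for unitary groups we use the place $\mathfrak p$. Let $B=TU_B$ be the upper triangular subgroup. Let $\mathcal S^{\mathbf H}$ be the Borel–Serre compactification for a neat tame level $K^p$, and let $\partial_P$ be the closed face of a parabolic subgroup $P$.

Let $Z$ be the whole space or a union of faces, and let $\kappa$ be a character of $T(\mathbb Z_p)$ with values in a complete noetherian local $\mathcal O$-algebra $R$. We denote by $C(Z,\kappa)$ the ordinary cochain complex of weight $\kappa$, and by $H^\bullet(Z,\kappa)$ its cohomology. The unramified Hecke operators and $T(\mathbb Q_p)$ act on it. If $T(\mathbb Q_p)$ acts through characters $(\psi_i)$, we call $(\psi_i\epsilon^{1-i})$ the *parameter*. We use the following known facts.

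**(O1)** ([KT, §6], [ACC, §5.2].) The complex $C(Z,\kappa)$ is perfect and commutes with base change in $R$. Let $\kappa^{-1}$ be the lowest weight of an algebraic representation $\mathcal V$, possibly multiplied by a finite character. Then projection to the lowest weight line identifies the ordinary cohomology with coefficients in a lattice of $\mathcal V$, and with the corresponding nebentypus, with $H^\bullet(Z,\kappa)$. We call these weights classical.

**(O2)** ([Sch], [ACC, §§2.3, 2.4].) Every system of eigenvalues modulo $\varpi$ has a semisimple Galois representation. For a Levi subgroup we multiply the representation and the parameter of each block by $\epsilon^{-n}$, where $n$ is the total size of the later blocks. Parabolic induction then corresponds to the direct sum. For $GL_a$ with an absolutely irreducible residual representation, the rational cohomology in a classical weight is cuspidal. It lies in the degrees $\binom a2,\dots,\binom a2+a-1$.

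**(O3)** ([NT, §3], [ACC, §§5.3, 5.4], and [Hau] for general $P$.) Let $P=MU$ be standard. At infinite level at $p$, the cohomology of $\partial_P$ is a sum of representations induced from the cohomology of spaces $\mathcal S^M_g$. Here $g$ runs over $P(\mathbb A_f^p)\backslash\mathbf H(\mathbb A_f^p)/K^p$. The Bruhat decomposition filters $C(\partial_P,\kappa)$, with graded pieces
$$\bigoplus_gC(\mathcal S_g^M,\kappa_w)[-\dim U_w],\qquad U_w=U\cap wU_Bw^{-1}.$$
The Kostant representative $w$ shuffles the parameters of the blocks, and this defines $\kappa_w$. The number $\dim U_w$ counts the pairs of characters from different blocks whose order is preserved. The map to the graded piece is evaluation at $w$, followed by projection to the top cohomology of $U_w(\mathbb Z_p)$. It is functorial in the inducing complex, so it commutes with the Hecke operators of $M$ and with restriction to smaller faces.

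**(O4)** ([CS]; in this form [Ko, Thm. 1.3].) Localize the cohomology of $U(a,a)$ at a generic maximal ideal. Then $H^i(k)=0$ for $i<a^2$ and $H^i_c(k)=0$ for $i>a^2$. Hence, for every weight, the ordinary complex consists of free modules in degrees $\ge a^2$. The complex with compact supports consists of free modules in degrees $\le a^2$.

We use (O3) only when a single $w$ survives localization. To check this we note that the center of a linear factor of $M$ acts through the idele class group. The product of the characters in its block is therefore the determinant of its Galois representation.

### 4.2 The Eisenstein cohomology of $GL_N$

Let $G=GL_N/F$, and let $P=MU$ and $P'=M'U'$ be of types $(n_1,n_2)$ and $(n_2,n_1)$. The block permutation $w_0$ identifies $M$ with $M'$. The exponents (2.1) determine a coefficient system $\mathcal V$ and a classical weight $\kappa$. We localize at the maximal ideal given by $\bar\rho$ and the flags of section 2.2.

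By (O2) the faces with three or more blocks disappear. The boundary complex becomes a sum $C(\partial_{12},\kappa)\oplus C(\partial_{21},\kappa)$, where the indices give the order of the $\bar\rho_\alpha$ on the blocks. By c) a single $w$ occurs in each summand. The orders at $\mathfrak p$ and $\bar{\mathfrak p}$ are opposite, so
$$H^i(\partial_{12},\kappa)=\bigoplus_gH^{i-n_1n_2}(\mathcal S_g^M,\kappa_w), \tag{4.1}$$
and similarly for $\partial_{21}$. We write $x_{12},x_{21}$ for the two restrictions of a class $x$. We will work in the degree
$$j=\tbinom N2+n_2-1 .$$
Since $j-n_1n_2=\binom{n_1}2+\binom{n_2}2+n_2-1$, the representation $\pi_1\otimes\pi_2$ contributes to (4.1) in this degree.

The next statement is the rank one theorem of [HR] and [Ra]. We recall the proof because we need all degrees.

**Lemma 4.1.** *Let $\sigma=\sigma_1\otimes\sigma_2$ be cuspidal with residual representations $\bar\rho_1,\bar\rho_2$. Suppose that its exponents satisfy (2.1) and $s_1\ge s_2$. Then its generalized Hecke eigenspace in the complex cohomology of $\mathcal S^G$ restricts isomorphically onto the graph of the standard intertwining operator $T(0)$ from the $\sigma$-part of $\partial_{12}$ to that of $\partial_{21}$.*

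*Proof.* These two parts make up the eigenspace in the boundary, by strong multiplicity one. By [MW] the eigenvalues do not occur in the discrete spectrum. So restriction is injective, and the Eisenstein series is holomorphic at our point of the closed positive chamber. The image therefore contains the graph, which has half the dimension. The same holds for $\sigma_2^\vee\otimes\sigma_1^\vee$. The two images annihilate each other under Poincaré duality, so neither is larger. ∎

### 4.3 The arithmetic of the constant term

Let $S\supset\Sigma$. Let $\Delta,\Delta'$ be the groups of two finite abelian $p$-extensions of $F$ which ramify in disjoint subsets of $S\setminus\Sigma$. Let $\boldsymbol\chi,\boldsymbol\psi$ be their tautological characters, and put
$$R=\mathcal O[\Delta\times\Delta'],\qquad\boldsymbol\rho_1=\rho_1\otimes\boldsymbol\chi\boldsymbol\psi,\qquad\boldsymbol\rho_2=\rho_2\otimes\boldsymbol\psi .$$
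Let $\lambda$ be the $R$-valued system of Hecke eigenvalues of $\boldsymbol\rho_1\oplus\boldsymbol\rho_2$.

For a character $\chi$ of $\Delta$ let $L^S(s,\chi)$ be the completed $L$-function of $\pi_1\chi\times\pi_2^\vee$ without the factors at $S\setminus\Sigma$. We call $\chi$ *good* if $(W\otimes\chi)|_{G_v}$ has, in characteristic zero, no constituent $1$ or $\epsilon^{\pm1}$ for $v\in S$. The *ideal of denominators* $\mathfrak d\subset R$ consists of the $y$ for which there is a $\Theta\in R$ with
$$\Theta(\chi,\psi)\,L^S(1,\chi)=y(\chi,\psi)\,L^S(0,\chi)\qquad\text{for all good }\chi\text{ and all }\psi .$$

**Proposition 4.2.** *There are a tame level, hyperspecial outside $S$, and a class $\omega\in H^j(\partial_{12},\kappa)$ with the following property. If $h$ is a Hecke operator and $h\omega=x_{12}$ modulo torsion for some $x\in H^j(\mathcal S^G,\kappa)$, then $\lambda(h)\in\mathfrak d$.*

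*Proof.* Choose a level for $M$ at which $\pi_1\otimes\pi_2$ occurs and which is hyperspecial outside $\Sigma$. Let $Y$ be the localized ordinary cohomology of $M$ in degree $j-n_1n_2$. Choose a surjective Hecke eigenfunctional $\mathrm{pr}:Y\to\mathcal O$ for $\pi_1\otimes\pi_2$, and $\varphi\in Y$ with $\mathrm{pr}(\varphi)=1$.

The map $(g_1,g_2)\mapsto(\det g_1,\det g_1\det g_2)$ sends the level group onto $\Delta\times\Delta'$. Let $K_M$ be the kernel. The space of level $K_M$ is a trivial covering, and its cohomology is $Y\otimes R$. At $v\in S$, $v\nmid p$, we take the level
$$K_v=U'^-(\mathfrak p_v^n)\,K_{M,v}\,U'(\mathcal O_v),\qquad n\gg0,$$
where $K_{M,v}$ is regarded as a subgroup of $M'$.

Let $\omega$ be the class $\varphi\otimes1$ in the summand of (4.1) for which $g=w_0$ at these places. Given $x$, the component of $x_{21}$ at $g=1$ lies in $Y\otimes R$. Let $\Theta\in R$ be its image under $\mathrm{pr}\otimes1$.

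Fix a good $\chi$ and any $\psi$, and pass to the corresponding eigenspace. Write
$$T(s)=\frac{L^S(s,\chi)}{L^S(s+1,\chi)}\,T^0(s).$$
We will see that $T^0$ is holomorphic at $0$. Then Lemma 4.1 gives
$$L^S(1,\chi)\,x_{21}=L^S(0,\chi)\,T^0(0)\,x_{12}. \tag{4.2}$$
If $s_1<s_2$ we apply the lemma with the blocks interchanged and use that the two intertwining operators are mutually inverse. It remains to show that the component of $T^0(0)\omega$ at $g=1$ is $u(\chi)\varphi$ in this eigenspace, with $u\in\mathcal O[\Delta]^\times$. The global measure contributes a power of the square root of the discriminant, which is a unit. The finite places outside $S$ contribute $1$.

*The places $v\in S$ prime to $p$.* The two cuspidal supports are disjoint because $\chi$ is good. Hence the local operator is holomorphic. The section $f$ is supported on $Pw_0U'(\mathcal O_v)$, so
$$\int_{U'(F_v)}f(w_0u)\,du=f(w_0).$$
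For $v\in\Sigma$ we have to divide by $L_v(0,\chi)/L_v(1,\chi)$. By c) this is the value of a unit of $\mathcal O[\Delta]$.

*The places above $p$.* After inverting $p$, the map (4.1) is evaluation at $w$ followed by projection to a Kostant constituent of $H^\bullet(\mathfrak u,\mathcal V)$. The lowest weight vector of this constituent is the product of the coordinate differentials of $U_w$, tensored with the $w$-translate of the lowest weight vector of $\mathcal V$. No constant intervenes, since $U_w(\mathbb Z_p)$ has volume one in these coordinates.

Induce in stages from $B$. The normalized ordinary vector is then an element $f_y$ of Casselman's basis [Ca], with $f_y(y)=1$. Here $y$ is the permutation which sorts the Satake parameters by valuation. For a simple reflection $s$ the local operator sends $f_y$ to $f_{sy}$ if $sy<y$. If $sy>y$ it sends $f_y$ to $\mathbf c(\xi)\mathbf c(\xi^{-1})f_{sy}$. In this formula $\xi$ is the quotient of the two parameters, and
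$$\mathbf c(\xi)=\frac{1-p^{-1}\xi}{1-\xi}$$
is their contribution to $L_v(0)/L_v(1)$.

Each pair of indices in $I_1\times I_2$ is interchanged once at $\mathfrak p$ and once at $\bar{\mathfrak p}$. By (2.1) the length decreases at one place and increases at the other. The two quotients $\xi,\xi'$ have valuations of opposite signs. The pair contributes $\mathbf c(\xi'^{-1})/\mathbf c(\xi)$ to $T^0$. By c), $\mathbf c(\xi)$ is a unit if $\operatorname{val}\xi>0$, and $p^{-1}$ times a unit if $\operatorname{val}\xi<0$. This remains true in $\mathcal O[\Delta]$ after the twist by $\boldsymbol\chi$. So the contribution is a unit.

*The infinite place.* Consider the principal series induced from the $N$ characters in any order. By Delorme's lemma [BW, III.3.3] its cohomology is $\Lambda^\bullet\mathfrak a^*\otimes\mathbb C\eta$. Here $\mathfrak a$ is the Lie algebra of the positive diagonal matrices modulo scalars. The Kostant class $\eta$ is a product of coordinate differentials, tensored with a translate of the lowest weight vector of $\mathcal V$ by permutation matrices. Up to sign this normalization is transitive in stages, and it is the one which we just used at $p$. We claim that the local operator is
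$$\zeta\otimes\eta\longmapsto\pm\frac{L_\infty(0)}{L_\infty(1)}\;w_0^{-1}\zeta\otimes\eta'. \tag{4.3}$$

The rank one operators are holomorphic by (2.1). Multiplication by $\mu\in\mathfrak a^*$ is the Bockstein map for the first order deformation of the inducing character in the direction $\mu$. The operator extends to this deformation, so it suffices to treat $\zeta=1$. Delorme's isomorphism is functorial, and this reduces us to $GL_2(\mathbb C)$.

Let the quotient of the two characters be $z^{n+1}\bar z^{-n'-1}$ with $n,n'\ge0$; the conjugate case is the same. On hyperbolic space $\eta$ is the form $(zX+Y)^n\bar X^{n'}dz$. We find the coefficient of $\eta'$ by pairing the Weyl translate of $\eta$ with the dual Kostant form and integrating over the horosphere of height one. There the Weyl element sends $z$ to $z'=-\bar z/(1+|z|^2)$. The coefficient is
$$\pm\int_{\mathbb C}(1+zz')^n\,\frac{\partial z'}{\partial\bar z}\,|dz\wedge d\bar z|=\pm\int_{\mathbb C}\frac{|dz\wedge d\bar z|}{(1+|z|^2)^{n+2}}=\pm\frac{2\pi}{n+1},$$
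as in [Ha2] and [Be1]. This is $\pm\Gamma_{\mathbb C}(n+1)/\Gamma_{\mathbb C}(n+2)$, and (4.3) follows.

Now (4.2) reads $\Theta(\chi,\psi)L^S(1,\chi)=(u\lambda(h))(\chi,\psi)\,L^S(0,\chi)$. ∎

## 5. The boundary of $U(N,N)$

### 5.1 The choice of the shuffle

We regard $G$ as the Siegel Levi subgroup of $\tilde G=U(N,N)$, with the normalization (O2). We put $d=N^2$, $\rho_3=\rho_1^\dagger$ and $\rho_4=\rho_2^\dagger$. Let $\delta_1,\dots,\delta_N$ and $\delta_1^\dagger,\dots,\delta_N^\dagger$ be the diagonal characters of $\rho$ and $\rho^\dagger$ at $\mathfrak p$. In this section we make the following assumption, which we will arrange by a twist.

$(*)$ The representation $\bar\rho\oplus\bar\rho^\dagger$ is generic, and the places above $p$ are neutral for $\operatorname{Hom}(\bar\rho,\bar\rho^\dagger)$. Among the $2N$ residual characters, the subsets belonging to $\bar\rho_1,\dots,\bar\rho_4,\bar\rho,\bar\rho^\dagger$ are determined by their size and their product.

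We arrange the $2N$ characters in $N$ consecutive pairs, the $i$-th pair being
$$(\delta_i,\delta_i^\dagger)\ \text{ if } i\in I_1,\qquad(\delta_i^\dagger,\delta_i)\ \text{ if }i\in I_2. \tag{5.1}$$
We localize at the maximal ideal with Galois representation $\bar\rho\oplus\bar\rho^\dagger$ and this residual parameter. In (O3) the Siegel faces have the following shifts:
$$\tbinom N2+n_1\ \text{ for }\tilde G,\qquad\tbinom{n_1+1}2\ \text{ for }U(n_1,n_1)\text{ and }\bar\rho_1,\qquad\tbinom{n_2}2\ \text{ for }U(n_2,n_2)\text{ and }\bar\rho_2. \tag{5.2}$$
The first shift moves the degree $j$ to $d-1$.

We choose a tame level for $\tilde G$, hyperspecial outside $S$, which induces on $G$ the level of Proposition 4.2. At the places of $S$ prime to $p$ we may multiply that level by a deep principal congruence subgroup.

Let $\Lambda$ be the relevant local factor of $\mathcal O[[T(\mathbb Z_p)]]$ for $\tilde G$, and let $\tilde{\mathbb T}$ be the algebra of unramified Hecke operators over $\Lambda$. Let $\mathcal J\subset\tilde{\mathbb T}$ be the annihilator of
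$$H^d_!=\operatorname{image}\big(H^d_c(\mathcal S^{\tilde G},\Lambda)\to H^d(\mathcal S^{\tilde G},\Lambda)\big).$$
Under the shuffle (5.1) the weight $\kappa$ gives a point of $\Lambda$, which in general is not classical. Through this point and the Satake map we regard $\lambda$ as a homomorphism $\tilde{\mathbb T}\to R$.

### 5.2 Lifting boundary classes

**Proposition 5.1.** *For $h\in\mathcal J$ and every $\omega\in H^j(\partial_{12},\kappa)$ there is an $x\in H^j(\mathcal S^G,\kappa)$ with $x_{12}=h\omega$ modulo torsion.*

*Proof. Step 1: torsion in the middle degree.* Consider a weight with values in a domain $R_0$. By (O4) the module $H^d(\mathcal S^{\tilde G},R_0)$ is torsion free, and it surjects onto $H^d(\partial\mathcal S^{\tilde G},R_0)$. The kernel is the image of $H^d_c(\mathcal S^{\tilde G},R_0)=H^d_c(\mathcal S^{\tilde G},\Lambda)\otimes R_0$, and $h$ kills it. If a non zero multiple of a class lies in the kernel, then $h$ kills this class too. Hence $h$ kills the $R_0$-torsion of $H^d(\partial\mathcal S^{\tilde G},R_0)$.

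*Step 2: the faces.* Let $Z_a$ be the face with Levi subgroup $GL_a\times U(N-a,N-a)$. For $a<b<N$ a Galois representation coming from $Z_a\cap Z_b$ or from one of its faces has at least five constituents. These faces disappear after localization, and we get a Mayer–Vietoris sequence
$$\bigoplus_{a\le N}H^{d-1}(Z_a)\to\bigoplus_{a<N}H^{d-1}(Z_a\cap Z_N)\xrightarrow{\ \mathrm{mv}\ }H^d(\partial\mathcal S^{\tilde G}). \tag{5.3}$$
We decompose each term under the Hecke algebra of its Levi subgroup. By (O3), $(*)$ and (5.2), the map
$$H^j(\mathcal S^G)\to H^j(\partial_{12})\oplus H^j(\partial_{21})$$
is a direct summand of the restriction from $Z_N$.

*Step 3: the two other faces.* Just one other summand in (5.3) maps to $H^j(\partial_{12})$. It belongs to $GL_{n_1}\times U(n_2,n_2)$, with $\bar\rho_1$ on the linear factor. The rational cohomology of the unitary factor lies in degrees $\geq n_2^2$ by (O4). That of the $\bar\rho_2$-part of its boundary lies in degrees at most
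$$\tbinom{n_2}2+\tbinom{n_2}2+n_2-1=n_2^2-1,$$
by (O2) and (5.2). Over $E$ we may pass to a product level and use the Künneth formula. We conclude:

(i) After inverting $p$, the faces $Z_a$ with $a<N$ map to zero in $H^j(\partial_{12})$.

For $\partial_{21}$ the other face belongs to $GL_{n_2}\times U(n_1,n_1)$. The localized boundary of the unitary factor is its Siegel face. The rational cohomology of its $\bar\rho_1$-part lies in degrees at least $\binom{n_1+1}2+\binom{n_1}2=n_1^2$. In these degrees restriction to the boundary is surjective by (O4). We conclude:

(ii) After inverting $p$, the image of $H^{d-1}(Z_{n_2})$ contains the summand $H^j(\partial_{21})$.

*Step 4: a deformation.* Let $\Gamma$ be the group of the cyclotomic $\mathbb Z_p$-extension, and put $R_0=\mathcal O[[\Gamma]]$. We twist the coordinates of $\kappa$ in $I_1$ by the universal character and obtain a weight $\boldsymbol\kappa$. Twisting on $GL_{n_1}$ identifies $H^\bullet(\partial_{12},\boldsymbol\kappa)$ with $H^\bullet(\partial_{12},\kappa)\otimes R_0$, and likewise for $\partial_{21}$. So (ii) also holds in weight $\boldsymbol\kappa$. Put $\boldsymbol\omega=\omega\otimes1$.

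We claim that a non zero multiple of $\boldsymbol\omega$ extends to $\mathcal S^G$. Let $C'$ be the fibre of $C(\mathcal S^G,\boldsymbol\kappa)\to C(\partial_{12},\boldsymbol\kappa)$. Specialize $R_0$ at the pro-$p$ part of $\epsilon^n$, where $n=\max(0,2s_2-2s_1)$. This gives a classical weight which satisfies (2.1) and $s_1\ge s_2$.

Let $\sigma$ be any cuspidal constituent of $H^j(\partial_{12},\kappa)[1/p]$. By Lemma 4.1 the specialized complex $C'[1/p]$ is acyclic at the eigenvalues of the twist of $\sigma$. By Nakayama's lemma some Hecke operator kills $H^\bullet(C')$ and is non zero at these eigenvalues. It acts on the $\sigma$-part of $H^j(\partial_{12},\boldsymbol\kappa)$ by a non zero element of $R_0$. So the image of $\boldsymbol\omega$ in $H^{j+1}(C')$ is torsion, which is the claim.

*Step 5: conclusion.* By the claim and (ii), a non zero multiple of $\boldsymbol\omega$ lies in the image of the first map of (5.3). Thus $\mathrm{mv}(\boldsymbol\omega)$ is torsion, and $\mathrm{mv}(h\boldsymbol\omega)=0$ by Step 1. We specialize to $\kappa$ and find that $h\omega$ lies in the image of the first map of (5.3). Projection to $H^j(\partial_{12},\kappa)$ and (i) give the class $x$. ∎

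### 5.3 The construction of extensions

Put $\boldsymbol\rho_3=\boldsymbol\rho_1^\dagger$ and $\boldsymbol\rho_4=\boldsymbol\rho_2^\dagger$. For $\alpha=2,3,4$ let $X_\alpha=X_S(\operatorname{Hom}(\boldsymbol\rho_1,\boldsymbol\rho_\alpha))$. The Fitting ideal of $X_2$ is generated by
$$D^\vee=\det C_S(W^\vee\otimes\boldsymbol\chi^{-1})\in\mathcal O[\Delta].$$
Let $\mathfrak f\subset R$ be the Fitting ideal of $X_3\oplus X_4$.

**Proposition 5.2.** *We have $\mathfrak f^{\,n}D^\vee\subset\lambda(\mathcal J)R$, where $n$ is bounded in terms of $\bar\rho$ and $\#S$.*

*Proof.* We may assume $H^d_!\ne0$. This module is torsion free over $\Lambda$. On a dense open set of weights its formation commutes with specialization, and inner cohomology in regular weight is cuspidal. So $\mathbb T=\tilde{\mathbb T}/\mathcal J$ embeds into a product of fields, indexed by ordinary cusp forms $y$ whose weights are as regular as we wish.

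Each $y$ has a $2N$-dimensional Galois representation $r_y\cong r_y^\dagger$, unramified outside $S$. At $\mathfrak p$ it is upper triangular, with the parameter of $y$ on the diagonal ([ACC, Thm. 2.3.3 and §5.4]). The algebra $\mathcal A$ generated over $\mathbb T$ by the image of $\prod r_y$ is finite ([WE, Prop. 3.6]). By [BC1, Thm. 1.4.4] it is a generalized matrix algebra $\bigoplus M_{n_\alpha\times n_\beta}(\mathcal A_{\alpha\beta})$, indexed by the four residual constituents.

No $r_y$ has a subrepresentation which lifts $\bar\rho_1$. To see this let $h_i,h_i^\dagger$ be the exponents of $\epsilon$ in the positions of $\delta_i,\delta_i^\dagger$. The determinant of such a subrepresentation would be an algebraic Hecke character whose two exponents have the sum
$$\sum_{i\in I_1}(h_i-h_i^\dagger+1-2N).$$
By (5.1) this is large for a very regular weight. But $y$ is unitary, so the absolute values of its Frobenius eigenvalues at a fixed split prime lie between positive bounds independent of $y$. This is a contradiction.

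Divide the points $y$ into those where $\mathcal A_{21}$ is non zero and the others. Then $\mathcal J=\mathcal J'\cap\mathcal J''$ accordingly. We treat each non empty set separately, replacing $\mathbb T$ and $\mathcal A$ by their images. For the first set $\mathcal A_{21}$ is a faithful module. For the second set $\mathcal A_{21}=0$, and $\mathcal A_{31}\oplus\mathcal A_{41}$ is faithful by the previous paragraph. A faithful module has Fitting ideal zero, and this ideal stays zero after base change.

Let $\bar R$ be the quotient of $R$ by $\lambda(\mathcal J')$ or $\lambda(\mathcal J'')$, respectively, and put $A_{\alpha\beta}=\mathcal A_{\alpha\beta}\otimes_{\mathbb T}\bar R$. Over $\bar R$ the trace is that of $\bigoplus\boldsymbol\rho_\alpha$. By [BC1, Prop. 1.5.1] we have
$$A_{\alpha\beta}A_{\beta\alpha}=0\qquad(\alpha\neq\beta). \tag{5.4}$$
Put $A'_{\alpha\beta}=\sum_{\gamma\ne\alpha,\beta}A_{\alpha\gamma}A_{\gamma\beta}$. A homomorphism from $A_{\alpha\beta}/A'_{\alpha\beta}$ to a module $Y$ defines an $\mathcal A$-module which is an extension of $\boldsymbol\rho_\beta\otimes\bar R$ by $\boldsymbol\rho_\alpha\otimes Y$. It splits only if the homomorphism is zero ([BC1, Thm. 1.5.5]).

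We check the local conditions for $\beta=1$. Let $v\mid p$, and let $\mathcal B$ be the image of $\mathbb T[G_v]$ in $\mathcal A$. The residual diagonal characters are distinct. So $\mathcal B$ has corresponding orthogonal idempotents $f_1,\dots,f_{2N}$ with sum $1$, and $f_a\mathcal Bf_b=0$ for $a>b$. They give a $G_v$-stable filtration on every $\mathcal A$-module. On $\boldsymbol\rho_\alpha\otimes\bar R$ this is the given flag, because the order of the distinct residual characters determines it.

A linear splitting of the extension which respects the $f_a$ gives a cocycle on $G_v$ with values in the maps that preserve the filtrations. By (5.1) the character $\delta_i$ precedes $\delta^\dagger_i$ for $i\in I_1$, and by duality the same holds at $\bar{\mathfrak p}$. So these maps form exactly $\operatorname{Hom}_v^+$. It follows that $A_{\alpha1}/A'_{\alpha1}$ is a quotient of $X_\alpha$. In particular
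$$\mathfrak fA_{31}\subset A_{32}A_{21}+A_{34}A_{41},\qquad\mathfrak fA_{41}\subset A_{42}A_{21}+A_{43}A_{31}.$$
We apply these inclusions twice and use (5.4). In the first case $\mathfrak f^2$ kills $A'_{21}$. In the second case it kills $A_{31}\oplus A_{41}$.

By (5.4), these modules are generated by products, along paths without repetition, of generators of the $A_{\alpha\beta}/A'_{\alpha\beta}$. Such a quotient needs at most $\dim H^1(G_{F,S},\operatorname{Hom}(\bar\rho_\beta,\bar\rho_\alpha))$ generators. So our modules have at most $n_0$ generators, with $n_0$ bounded in terms of $\bar\rho$ and $\#S$.

Taking Fitting ideals we get $\mathfrak f^{2n_0}D^\vee\subset\lambda(\mathcal J')R$ and $\mathfrak f^{2n_0}\subset\lambda(\mathcal J'')R$. We multiply the two inclusions. ∎

## 6. The prime factorization

### 6.1 Prime factors give Selmer classes

**Theorem 6.1.** *Assume a)–d). Let $S\supset\Sigma$, and let $\Delta$ be the group of a finite abelian $p$-extension of $F$ unramified outside $S\setminus\Sigma$. Then there is a $\Theta\in\mathcal O[\Delta]$ with*
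$$\Theta(\chi)\,L^S(1,\chi)=D^\vee(\chi)\,L^S(0,\chi)\qquad\text{for all good }\chi. \tag{6.1}$$
*In particular, if $L(0)L(1)\ne0$, then*
$$-\ell(W^\vee)\ \le\ \operatorname{val}\frac{L(0,\pi_1\times\pi_2^\vee)}{L(1,\pi_1\times\pi_2^\vee)}\ \le\ \ell(W).$$

*Proof. A twist of order prime to $p$.* Let $F_1$ be the field cut out by $\bar\rho,\bar\rho^c,\bar\epsilon$. Replacing $z$ by a power $z^{p^a}$, we may assume that its order $e$ on $F_1$ is prime to $p$. Choose a prime $l\notin S$ which shows that $\bar\rho$ is generic, and a large prime $r$.

By Chebotarev's theorem there is a prime $l_0\equiv1\bmod 2er$ with Frobenius $z$ on $F_1$, modulo which neither $l$ nor any prime below $S$ is an $r$-th power. Here we use that $z$ fixes $\mathbb Q^{ab}$. Let $\theta$ be a Dirichlet character of conductor $l_0$ and order $2er$. We twist both $\pi_\alpha$ by $\theta|_{G_F}$, and we add the neutral places above $l_0$ to $\Sigma$ and $S$. This changes neither the assumptions nor the assertion.

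The module $\operatorname{Hom}(\bar\rho,\bar\rho^\dagger)$ is multiplied by $\theta^{-2}$. On the decomposition groups at $S$ and $l$ the order of $\theta$ is divisible by $r$, while $r\nmid[F_1:\mathbb Q]$. Hence $(*)$ now holds, and all places of $S$ are neutral for the factors $U$ in d).

*A twist of $p$-power order.* We apply section 3.2 to these $U$, with $F_0=\mathbb Q$. The field $\mathcal L$ is generated by $F_1$, $\mu_{p^\infty}$ and the field of $\theta$. The inertia group $I_{l_0}$ has central image in $\operatorname{Gal}(\mathcal L/\mathbb Q)$. It acts on $U$ by $\theta^{-2}$ and on $U^*$ by $\theta^2$. This gives $U\not\cong U^*$ and the required vanishing of $H^1$.

For each $U$ some element of $zI_{l_0}$ has the eigenvalue $1$ on $U$. If $\gamma\in I_{l_0}$ and $\theta(\gamma)$ has order $r$, then $\tau_0=z\gamma$ has this eigenvalue on no $U$. By Lemma 3.1 there is a single finite family $(\tau_q)$ in $G_{\mathcal L}zI_{l_0}$ such that the $B_{\tau_q}$ span for every $U$.

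By d) we have $\dim H\le\dim H^*$. So by Lemma 3.2 the Fitting ideal of $X_{S_m}(U\otimes\mathcal R_m)$ contains an element whose lowest term has degree independent of $m$.

We take $\Delta'=\Delta_m$, identified with itself in such a way that $\boldsymbol\psi^{-2}$ is the character of section 3.2. The new primes act on $\bar W\oplus\bar W^c$ as $z$ does, so they are neutral for $\bar W$. Passing from $S$ to $S_m$ therefore changes (6.1) only by units of $\mathcal O[\Delta]$.

By Shapiro's lemma and dévissage, the image of $\mathfrak f$ in $\mathcal R_m$ contains the product of the Fitting ideals for the $U$. The exponent $n$ of Proposition 5.2 is bounded independently of $m$. For large $m$ the ideal $\mathfrak f^n$ therefore contains an element
$$a=\sum_{\gamma\in\Delta'}a_\gamma\gamma,\qquad a_\gamma\in\mathcal O[\Delta],$$
which is non zero in $k[\Delta']$. One of the $a_\gamma$ is a unit.

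Propositions 5.2, 5.1 and 4.2 give $aD^\vee\in\lambda(\mathcal J)R\subset\mathfrak d$. Neither $D^\vee$ nor the $L$-values depend on $\psi$. We compare the coefficients of $\gamma$, divide by $a_\gamma$, and obtain (6.1).

For $S=\Sigma$ and $\Delta=1$ this is the first inequality, by (3.1). The second follows by interchanging $\pi_1$ and $\pi_2$. By the functional equation this inverts the ratio and multiplies it by the conductor, which is prime to $p$. ∎

### 6.2 The exact exponent

**Theorem 6.2.** *Assume a)–e) and $L(0)L(1)\neq0$. If $\varpi$ divides the numerator or the denominator of $L(0)/L(1)$, then*
$$\ell(W)=\ell(W^\vee)+\operatorname{val}\frac{L(0,\pi_1\times\pi_2^\vee)}{L(1,\pi_1\times\pi_2^\vee)} .$$
*In particular, if one of the two Selmer groups is finite, so is the other.*

*Proof.* By symmetry we may assume $\nu>0$. We may also assume that at least one length is finite. Theorem 6.1 gives $\ell(W)\geq\nu>0$.

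*The primes.* We apply section 3.2 with $F_0=F$, $\mathcal L=F_W$ and $\tau_0=z$. The module $U$ is $\bar W$, and also $\bar W^\vee$ if $\ell(W^\vee)>0$. The $\tau_q$ are of the form $g\tau$, with $\tau$ from e) and $g\in G_{\mathcal L}$. If $\tau$ has an eigenvalue congruent to $1$ on $W^c$, we also include the elements $cg\tau c$ and take the primes in conjugate pairs. Otherwise the conjugate places are neutral and we simply add them to $S_m$, as we do for the primes $q'$.

Each $g$ gives at most four bilinear forms, and we want all of them to be non zero. Since $p>10$, a product of five non zero polynomial functions of degree at most two is non zero. By Lemma 3.1 the forms for such $g$ therefore still span. So we can satisfy the hypotheses of Lemma 3.3. We also require that the Frobenius elements agree with the $\tau_q$ on $W/p^m$.

Put $D_m=\det C_{S_m}(W\otimes\boldsymbol\chi)\in\mathcal O[\Delta_m]$. Theorem 6.1 gives an element $\Theta_m$ for $D_m^\vee$. With $\pi_1,\pi_2$ interchanged it gives an element $\Theta_m^\vee$ for $D_m$.

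*The functional equation.* For $v\in S_m\setminus\Sigma$ choose a Frobenius element $\phi_v$, and put
$$P_v(s)=\det(1-q_v^{-s}\phi_v\mid W\otimes\boldsymbol\chi).$$
Let $P_v^\vee(s)$ be the same expression for the dual. Let $C$ be the conductor of $L(s)$. For good $\chi$, (6.1) and the functional equation give
$$(\Theta_m\Theta^\vee_m)(\chi)=C\,(D_mD_m^\vee)(\chi)\prod_v\mu_v(\chi).$$
Here $\mu_v(\chi)=q_v^{n_1n_2}$ if $\chi$ is ramified at $v$. Otherwise $\mu_v$ is $P_v(0)P_v^\vee(0)/(P_v(1)P_v^\vee(1))$. If one of the two critical values vanishes at $\chi$, then both sides are zero by (6.1).

The difference $P_v(0)P_v^\vee(0)-q_v^{n_1n_2}P_v(1)P_v^\vee(1)$ is divisible by $p^{2m}$. The idempotent of the inertia group has denominator at most $p^m$. So $P_v(1)P_v^\vee(1)\mu_v$ is given by an element of $\mathcal O[\Delta_m]$ which is congruent to $P_v(1)P^\vee_v(1)$ modulo $p^m$. The element $b_m=\prod_vP_v(0)P_v(1)P_v^\vee(1)$ vanishes at every character which is not good. We conclude that
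$$b_m^2\,\Theta_m\Theta_m^\vee\equiv C\,b_m^2\,D_mD_m^\vee\mod p^m\mathcal O[\Delta_m]. \tag{6.2}$$

*The limit.* Lift these elements to the compact ring $\Omega=\mathcal O[[u_q,t_q:q\in Q]]$, and pass to a subsequence along which they converge to $b,\Theta,\Theta^\vee,D,D^\vee$. By e) the constant term of $b$ is not zero. So (6.2) gives
$$\Theta\,\Theta^\vee=C\,D\,D^\vee$$
in the factorial ring $\Omega$. By Lemma 3.3 the lowest homogeneous part of $D$ modulo $\varpi$ is irreducible, and hence $D$ is prime. The same holds for $D^\vee$ if $\ell(W^\vee)>0$.

Put $e=\sum_q\operatorname{val}\det(1-\tau_q\mid W)$. By e) we have $0<e<\infty$. At the trivial character the quotients $P_v(0)/P_v(1)$ tend to $1$. By (3.1) and (6.1) the constant terms have the following valuations:

| $D$ | $D^\vee$ | $\Theta$ | $\Theta^\vee$ |
|---|---|---|---|
| $\ell(W)+e$ | $\ell(W^\vee)+e$ | $\ell(W^\vee)+\nu+e$ | $\ell(W)-\nu+e$ |

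In particular $\Theta$ and $\Theta^\vee$ are not units.

Suppose $\ell(W^\vee)>0$. Then $(\Theta,\Theta^\vee)$ equals $(D,D^\vee)$ or $(D^\vee,D)$ up to units. The second possibility forces $\nu=0$, since one length is finite. The first gives $\ell(W)=\ell(W^\vee)+\nu$.

Suppose $\ell(W^\vee)=0$. If $D$ divided $\Theta^\vee$, then $\Theta$ would divide $D^\vee$, and we would have $\nu\le0$. So $D$ divides $\Theta$, which gives $\ell(W)\le\nu$. Together with Theorem 6.1 this proves $\ell(W)=\nu$. ∎

### 6.3 A remaining question

The conjecture of Bloch and Kato also predicts $\ell(W)=\ell(W^\vee)$ when the ratio is a unit. If both Selmer groups are non zero, our argument leaves the two possibilities that $\Theta$ is a unit multiple of $D$ or of $D^\vee$. We excluded the second by means of $\nu\ne0$.

*Can the second possibility be excluded at every prime which satisfies a)–e)?*

The Euler factors at the auxiliary primes do not decide this, because they cancel in the ratio.
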